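\documentclass[reqno,12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section} \numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
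\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Superrigidity for holomorphic transformations\\ of operator balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\bigskip

\noindent{\bf Abstract.} The Margulis superrigidity theorem is extended to infinite-dimensional operator balls.
Let $\Gamma$ be a lattice, uniform or not, in a simple Lie group with finite center and real rank at least two.
We show that a representation of $\Gamma$ by compact perturbations of unitary operators is the direct sum of a
finite-dimensional representation and a representation of subexponential growth. If the perturbations belong to
a Schatten class, then the second summand is similar to a unitary representation. It follows that an action of
$\Gamma$ by fractional-linear maps on an operator ball of finite rank, or on a Schatten ball of infinite rank,
always preserves a finite-dimensional sub-ball. In particular, every representation of $\Gamma$ in a Pontryagin
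space is the orthogonal sum of a finite-dimensional and a unitary one.

\bigskip

\section{Introduction}\label{S:Intro}

Let $\B$ be the open unit ball of the space $L(K,H)$ of bounded operators between two Hilbert spaces. Our aim is
to describe the actions of $SL_n(\Z)$, $n\ge 3$, and of other lattices of higher rank on $\B$ by
fractional-linear (in the complex case, biholomorphic) transformations. We prove that for $\dim K<\infty$ every
such action preserves a finite-dimensional sub-ball and is linear in the complementary directions. The same is
true for arbitrary $K$ and $H$ if the orbit of $0$ lies in a Schatten class $\Sch_p$, $p<\infty$ (Theorem
\ref{T:ball}). Both facts come from the following result, in which no indefinite form is involved (Theorem
\ref{T:main}):
\begin{quote}
{\it if $\pi$ is a representation of such a lattice in a real or complex Hilbert space and all operators
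$\pi(\gamma)^*\pi(\gamma)-1$ belong to $\Sch_p$, then $\pi$ is similar to the direct sum of a finite-dimensional
representation and a unitary one.}
\end{quote}
The finite-dimensional summand is described by the classical theorem of Margulis \cite{Mar}.

Ostrovskii, Shulman and Turowska \cite{OST1}, \cite{OST2} proved that for $\dim K<\infty$ any group of
automorphisms of $\B$ with an orbit separated from the boundary has a fixed point. Thus bounded representations
in Pontryagin spaces are unitarizable; see also \cite{KST}. For unbounded orbits the answer depends on the group,
and Gromov \cite[Section 6]{Gro} suggested that an analogue of Margulis superrigidity should hold for these
infinite-dimensional symmetric spaces. Duchesne \cite{Duc} proved superrigidity for {\it uniform} lattices and
targets of {\it finite rank} by means of harmonic maps. Further results for targets of finite rank concern
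maximal representations \cite{DLP} and groups over non-archimedean fields \cite{Vio}. For lattices in products of
at least two groups there are general theorems of a different nature \cite{Mon}, \cite{GKM}. Our results cover
non-uniform lattices in simple groups, such as $SL_3(\Z)$, and targets of infinite rank, where they seem to be
new for uniform lattices as well. They also need no assumption on fixed points at the boundary.

The proof separates two cases according to the value of the {\it drift}, that is, the rate of growth of $\pi$
along typical geodesics of the locally symmetric space. If the drift is positive, then the multiplicative ergodic
theorem gives equivariant fields of idempotents of finite rank. We show that a minimal product of such fields
takes its values in a finite-dimensional space of operators. This allows us to remove a finite-dimensional piece
from $\pi$, and after finitely many steps the drift becomes zero (Proposition \ref{P:cofinite}).

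If the drift is zero, we use Ratner's theorem to show that there is no growth along {\it any} periodic geodesic
(Theorem \ref{T:drift}). So all operators $\pi(\gamma)$ have spectral radius $1$. A formula of Shulman and
Turovskii for the joint spectral radius turns this into subexponential growth of $\pi$, and strong property (T)
then produces an invariant scalar product.

The idea of extracting a finite-dimensional space of sections from Lyapunov subspaces is due to Margulis
\cite{Mar}. The difficulty in our setting is that the subspace with zero exponent is infinite-dimensional. The
scheme ``average a measure along unipotent subgroups, deduce subexponential growth, apply strong property (T)''
comes from the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH1}, \cite{BFH2}. Since we have
to deal only with periodic geodesics, the problem of escape of mass, which is central in \cite{BFH2}, does not
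arise here.

Groups with factors of rank one and groups over non-archimedean fields are not treated in this paper.

\section{Growth of representations: moving norms, drift, and other tools}\label{S:tools}

Throughout the paper $G$ is a connected semisimple Lie group with finite center, {\it all simple factors of which
have real rank at least two}, and $\Gamma$ is an irreducible lattice in $G$. (If $G$ is simple, every lattice is
irreducible.) The group $G$ acts from the right on $\Omega=\Gamma\backslash G$ and preserves a probability
measure $m$. The translate of a measure $\mu$ on $\Omega$ by $g\in G$ is denoted by $\mu g$. Let $(\X,d)$ be the
symmetric space of $G$ and let $o\in\X$. We write $d(g,h)=d(go,ho)$, and denote by $|\gamma|$ the word length
with respect to a finite symmetric generating set of $\Gamma$.

Let $\fg$ be the Lie algebra of $G$. An element $\exp X$ is {\it hyperbolic} if $\ad X$ is diagonalizable over
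$\R$. We fix a maximal connected abelian subgroup $A=\exp\fa$ consisting of hyperbolic elements; every hyperbolic
element is conjugate to an element of $A$. The root spaces of $\fa$ in $\fg$ are denoted by $\fg_\beta$. The
following facts will be used; for general information on lattices see \cite{Mar} and \cite{Mor}.

\begin{itemize}
\item[(F1)] There is a constant $C$ with $|\gamma|\le C(d(e,\gamma)+1)$ for all $\gamma\in\Gamma$ (Lubotzky,
Mozes and Raghunathan \cite{LMR}).

\item[(F2)] Each $a\in A\setminus\{e\}$ acts ergodically on $(\Omega,m)$ (Moore's theorem).

\item[(F3)] $H^1(\Gamma,V)=0$ for every finite-dimensional real or complex $\Gamma$-module $V$ (Margulis
\cite[Chapter IX]{Mar}). In particular, $\Gamma$ has no non-zero homomorphisms to $\R$.
\end{itemize}

The rank assumption enters our own arguments through the next lemma.

\begin{lemma}\label{L:roots}
For any linear form $\lambda$ on $\fa$, the spaces $\fg_\beta$ with $\beta\notin\R\lambda$ generate the Lie
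algebra $\fg$.
\end{lemma}

\begin{proof}
The sum of these spaces is invariant under brackets with the centralizer of $\fa$ and with the remaining root
spaces. So the subalgebra generated by it is an ideal. Every simple factor of $\fg$ has two non-proportional
roots and therefore meets this ideal non-trivially.
\end{proof}

Hilbert spaces can be real or complex, and in the real case ``unitary'' means ``orthogonal''. Since a
fractional-linear map determines its matrix only up to a scalar, we admit projective representations: a {\it
representation} is a map $\pi$ from $\Gamma$ to bounded invertible operators on a Hilbert space $\cH$ such that
$\pi(e)=1$ and $\pi(\gamma)\pi(\delta)$ differs from $\pi(\gamma\delta)$ by a scalar factor of modulus one.
Finite-dimensional representations are completely reducible by (F3). Indeed, the obstruction to complementing an
invariant subspace $V_1\subset V$ lies in $H^1(\Gamma,L(V/V_1,V_1))$, and the scalar factors cancel in
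$L(V/V_1,V_1)$. The {\it contragredient} representation is $\pi^\vee(\gamma)=(\pi(\gamma)^*)^{-1}$.

\begin{definition}
{\rm A representation $\pi$ is called {\it essentially unitary} if all operators $\pi(\gamma)^*\pi(\gamma)-1$ are
compact, and {\it $\Sch_p$-unitary} if they belong to $\Sch_p$. It is called {\it slow} if for each
$\varepsilon>0$ there is $C_\varepsilon$ with $\|\pi(\gamma)\|\le C_\varepsilon e^{\varepsilon|\gamma|}$ for all
$\gamma\in\Gamma$.}
\end{definition}

All three properties pass to $\pi^\vee$ and to restrictions to closed invariant subspaces. A representation with
a closed invariant subspace $Y$ is slow if and only if the representations in $Y$ and in $\cH/Y$ are slow. To see
the ``if'' part, note that the corner of a product of $n$ block triangular matrices is a sum of $n$ products, each
containing one corner and $n-1$ diagonal blocks.

\begin{lemma}\label{L:BW}
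If $\pi$ is essentially unitary and the spectral radius of each $\pi(\gamma)$ is at most $1$, then $\pi$ is slow.
\end{lemma}

\begin{proof}
For a finite set $M$ of operators, let $M^n$ be the set of products of $n$ elements of $M$. Let $\rho(M)$,
$\rho_e(M)$ and $r(M)$ be the upper limits of $\max_{T\in M^n}\varphi(T)^{1/n}$, where $\varphi$ is the norm, the
essential norm and the spectral radius, respectively. Shulman and Turovskii \cite{ST} proved that
$\rho(M)=\max\{\rho_e(M),r(M)\}$ in every reflexive Banach space. If $M$ is the image of our generating set, then
the right-hand side is at most $1$.
\end{proof}

Now we attach to $\pi$ a family of Hilbert norms on $\cH$. By (F1), $\|\pi(\gamma)^{\pm1}\|$ grows at most
exponentially in $d(e,\gamma)$. The number of elements of $\Gamma$ in a ball of $G$ grows at most exponentially
in the radius. So for a sufficiently large $s$ the series
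$$Q(g)=\sum_{\gamma\in\Gamma}t_\gamma(g)\,(\pi(\gamma)^{-1})^*\pi(\gamma)^{-1},\qquad
t_\gamma(g)=\frac{e^{-sd(g,\gamma)}}{\sum_{\delta\in\Gamma}e^{-sd(g,\delta)}},$$
converges in norm, locally uniformly in $g\in G$. The operators $Q(g)$ are positive and invertible. If $\pi$ is
essentially unitary, then $Q(g)-1$ is compact. We set $\|v\|_g=(Q(g)v,v)^{1/2}$. It follows from the definition
that
\begin{equation}\label{E:norms}
\|\pi(\gamma)v\|_{\gamma g}=\|v\|_g,\qquad \|v\|_h\le e^{sd(g,h)}\|v\|_g .
\end{equation}
Hence the formula
\begin{equation}\label{E:Dpi}
D_\pi(go,ho)=\sup_{v\ne0}\Bigl|\log\frac{\|v\|_g}{\|v\|_h}\Bigr|
\end{equation}
gives an example of the following notion.

\begin{definition}
{\rm A pseudometric $D$ on $\X$ is called {\it admissible} if it is $\Gamma$-invariant and $D\le sd$ for some
constant $s$.}
\end{definition}

Let $D$ be admissible; we write $D(g,h)=D(go,ho)$. For a fixed $g$, the function $x\mapsto D(x,xg)$ is a
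continuous function on $\Omega$ bounded by $sd(e,g)$. For a probability measure $\mu$ on $\Omega$ we put
$$\Lambda_\mu(g)=\int_\Omega D(x,xg)\,d\mu(x).$$
On the group of elements preserving $\mu$ this function is subadditive and satisfies
$\Lambda_\mu(g^{-1})=\Lambda_\mu(g)$. If $\mu g=\mu$, we define the {\it drift} by
$$\chi(g,\mu)=\lim_{n\to\infty}\frac1n\Lambda_\mu(g^n)=\inf_n\frac1n\Lambda_\mu(g^n).$$

\begin{lemma}\label{L:drift}
Let $\mu g=\mu$.

{\rm (i)} If $\mu'$ is an average of measures $\mu z$ over a compact set of elements $z$ commuting with $g$, then
$\chi(g,\mu')=\chi(g,\mu)$.

{\rm (ii)} If $g$-invariant probability measures $\mu_j$ converge weakly to $\mu$, then
$\limsup_j\chi(g,\mu_j)\le\chi(g,\mu)$.

{\rm (iii)} If $\mu h=\mu$, then $\chi(hgh^{-1},\mu)=\chi(g,\mu)$. If, in addition, $h$ commutes with $g$, then
$\chi(gh,\mu)\le\chi(g,\mu)+\chi(h,\mu)$.

{\rm (iv)} If $\mu$ is $A$-invariant, then $X\mapsto\chi(\exp X,\mu)$ is a seminorm on $\fa$.
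\end{lemma}

\begin{proof}
Statement (i) follows from $|D(xz,xzg^n)-D(x,xg^n)|\le 2sd(e,z)$. Statement (ii) holds because $\chi(g,\cdot)$ is
an infimum of continuous functions. The last two statements follow from the subadditivity and the local
boundedness of $\Lambda_\mu$.
\end{proof}

We say that $D$ has {\it zero drift} if $\chi(a,m)=0$ for all $a\in A$. By (iii), the same equality then holds
for all hyperbolic elements.

\section{Zero drift and periodic orbits}\label{S:zero}

In this section $D$ is an admissible pseudometric with zero drift. We are going to show that
$D(e,\gamma^k)=o(k)$ for every $\gamma\in\Gamma$.

\subsection{Arithmetic subgroups and equidistribution}

Let $G_0$ be the adjoint group of $G$. By the arithmeticity theorem \cite[Chapter IX]{Mar}, there is a connected
$\Q$-simple adjoint algebraic $\Q$-group ${\bf G}$ such that ${\bf G}(\R)^0=G_0\times G_c$, where $G_c$ is
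compact, and the projection of ${\bf G}(\Z)\cap{\bf G}(\R)^0$ to $G_0$ is commensurable with the image of
$\Gamma$. If ${\bf G}$ contains a non-trivial $\Q$-split torus, then $G_c$ is trivial.

The group ${\bf G}(\R)^0$ acts on $\X$ through $G_0$. The function $\Lambda_m$ is not affected by factoring out
the center, adding a compact factor, or passing to a subgroup of finite index in the lattice. Also, it suffices
to prove the relation $D(e,\gamma^k)=o(k)$ for some power of $\gamma$, since the sequence $D(e,\gamma^k)$ is
subadditive. So {\it in the proofs of this section we assume that $G={\bf G}(\R)^0=G_0\times G_c$ and that
$\Gamma$ has finite index in ${\bf G}(\Z)\cap G$.} Lemma \ref{L:roots} then applies to the Lie algebra of $G_0$.

For a $\Q$-subgroup ${\bf L}\subset{\bf G}$ we write $L={\bf L}(\R)^0$ and denote the Lie algebra of $L$ by
$\fl$. If $\Gamma\cap L$ is a lattice in $L$, then $\nu_L$ is the $L$-invariant probability measure on the orbit
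$\Gamma\backslash\Gamma L$. By the theorem of Borel and Harish-Chandra, this is the case if ${\bf L}$ is connected
and has no non-trivial $\Q$-characters. The orbit is compact if ${\bf L}$ is unipotent or is a $\Q$-anisotropic
torus. We need two results on equidistribution.

\begin{itemize}
\item[(E1)] Let $G_c$ be trivial, let $b\ne e$ be hyperbolic, and suppose that the subgroup
$N=\{u\in G: b^jub^{-j}\to e \text{ as } j\to+\infty\}$ has a compact orbit $\Gamma\backslash\Gamma N$. Then
$\nu_Nb^j\to m$ weakly as $j\to+\infty$. This is a standard consequence of mixing, see \cite[Section 2]{KM}.

\item[(E2)] Let $\{u_t\}$ be a unipotent one-parameter subgroup of $G$ and let ${\bf U}$ be the smallest
$\Q$-subgroup containing it. Then $\Gamma\cap U$ is a lattice in $U$, and the trajectory $\Gamma u_t$, $t\ge0$,
is uniformly distributed with respect to $\nu_U$. This is Ratner's theorem \cite{Rat} together with the
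description of orbit closures in \cite[Proposition 3.2]{Shah}.
\end{itemize}

\subsection{Subgroups containing an anisotropic maximal torus}

\begin{lemma}\label{L:torus}
Let ${\bf T}$ be a maximal torus of ${\bf G}$ which is defined and anisotropic over $\Q$. Then $\chi(a,\nu_L)=0$
for every connected $\Q$-subgroup ${\bf L}\supset{\bf T}$ and every hyperbolic $a\in L$.
\end{lemma}

\begin{proof}
A character of a connected group is determined by its restriction to a maximal torus. So ${\bf L}$ has no
non-trivial $\Q$-characters and $\nu_L$ is defined. Suppose that the statement fails, and take a counterexample
${\bf L}$ of the largest dimension. The group $L$ does not contain $G_0$. Indeed, otherwise the average of
$\nu_L$ over $G_c$ is $m$; hyperbolic elements commute with $G_c$, so Lemma \ref{L:drift}(i) would give
$\chi(a,\nu_L)=\chi(a,m)=0$. We start with the following claim.
\medskip

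$(*)$ {\it If $a\in L$ is hyperbolic and $\chi(a,\nu_L)>0$, then $\fl$ contains every nilpotent $Z\in\fg$ with
$\Ad(a)Z=Z$.}
\medskip

Put $u_t=\exp tZ$. Let ${\bf U}$ be the smallest $\Q$-subgroup containing all $lu_tl^{-1}$ with $l\in L$ and
$t\in\R$. It is connected. It is normalized by ${\bf L}(\Q)\cap L$, which is Zariski dense in ${\bf L}$. Hence
${\bf L}'={\bf U}{\bf L}$ is a connected $\Q$-group, and $L'=UL$.

For a proper $\Q$-subgroup of ${\bf U}$, the set of those $l\in L$ for which $\Ad(l)Z$ lies in its Lie algebra is
a proper analytic subset of the connected group $L$, so it has measure zero. There are only countably many
$\Q$-subgroups. Therefore, for almost every $l$, the smallest $\Q$-subgroup containing the single one-parameter
group $\{lu_tl^{-1}\}$ is ${\bf U}$. By (E2), for such $l$ the trajectory $\Gamma lu_t=\Gamma(lu_tl^{-1})l$ is
uniformly distributed with respect to $\nu_Ul$. This measure depends only on the coset $(\Gamma\cap L)l$, because
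$\Gamma\cap L$ normalizes both $U$ and $\Gamma$. By dominated convergence,
$$\mu_R:=\frac1R\int_0^R\nu_Lu_t\,dt\ \longrightarrow\ \int_{(\Gamma\cap L)\backslash L}\nu_Ul\,d\nu_L(l)
\qquad(R\to\infty).$$
The limit is invariant under $L$ and under $U$, and it is concentrated on $\Gamma\backslash\Gamma L'$. So it is
$\nu_{L'}$. Since $u_t$ commutes with $a$, Lemma \ref{L:drift}(i) gives $\chi(a,\mu_R)=\chi(a,\nu_L)$, and Lemma
\ref{L:drift}(ii) gives $\chi(a,\nu_{L'})>0$. By the choice of ${\bf L}$ we get ${\bf L}'={\bf L}$, which proves
$(*)$.
\medskip

Now fix a hyperbolic $a\in L$ with $\chi(a,\nu_L)>0$. Replacing $A$ by a conjugate, we may assume that $a\in A$.
Let us show that $A\subset L$. The centralizer of $a$ in $\fg$ is reductive. Write it as
$\mathfrak{c}\oplus\mathfrak{s}\oplus\mathfrak{k}$, where $\mathfrak{c}$ is its center, and $\mathfrak{s}$ and
$\mathfrak{k}$ are the sums of its non-compact and compact simple ideals. The algebra $\mathfrak{s}$ is spanned
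by nilpotent elements, so $\mathfrak{s}\subset\fl$ by $(*)$. The semisimple element $a$ lies in a maximal torus
of ${\bf L}$, and this torus is maximal in ${\bf G}$ because ${\bf L}\supset{\bf T}$. Its Lie algebra is a
maximal abelian subalgebra of $\fg_\C$ which commutes with $\mathfrak{c}$. Hence $\mathfrak{c}\subset\fl$.
Finally $\fa\subset\mathfrak{c}\oplus\mathfrak{s}$, since the operators $\ad X$, $X\in\fa$, are diagonalizable
over $\R$.

Thus $X\mapsto\chi(\exp X,\nu_L)$ is a non-zero seminorm on $\fa$. Choose a linear form $\lambda\ne0$ vanishing
on its kernel. If $\beta\notin\R\lambda$, then the seminorm is positive at some point of $\ker\beta$, and $(*)$
shows that $\fg_\beta\subset\fl$. By Lemma \ref{L:roots} we get $G_0\subset L$, a contradiction.
\end{proof}

\subsection{From averages to a single orbit}

\begin{lemma}\label{L:nil}
Let $N$ be a closed connected nilpotent subgroup of $G$ with a compact orbit $\Omega_N=\Gamma\backslash\Gamma N$.
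If $\gamma\in\Gamma$ normalizes $N$ and $\chi(\gamma,\nu_N)=0$, then $D(e,\gamma^k)=o(k)$.
\end{lemma}

\begin{proof}
The group $N'$ generated by $\gamma$ and $N$ preserves $\Omega_N$ and $\nu_N$. For $w\in N'$ put
$\Lambda(w)=\Lambda_{\nu_N}(w)$ and $\Lambda^*(w)=\max_{x\in\Omega_N}D(x,xw)$. Take a compact set $E\subset N$
such that $xE=\Omega_N$ for all $x\in\Omega_N$, and let $C=s\max_{f\in E}d(e,f)$. For the commutator
$[w,f]=w^{-1}f^{-1}wf$ we have
\begin{equation}\label{E:comm1}
\Lambda([w,f])\le 2\Lambda(w)+2C\qquad(f\in E).
\end{equation}
Given $x\in\Omega_N$, choose $f\in E$ such that $D(xf,xfw)\le\Lambda(w)$. We lift $x$ to $G$ and apply the
triangle inequality to the points $x$, $xf$, $xfw$, $xfw[w,f]=xwf$, $xw$. This gives
\begin{equation}\label{E:comm2}
\Lambda^*(w)\le\Lambda(w)+2C+\sup_{f\in E}\Lambda^*([w,f]).
\end{equation}
The element $[w,f]$ belongs to the nilpotent group $N$, so after a fixed number of further commutations with
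elements of $E$ we arrive at $e$. Iterating \eqref{E:comm2} and using \eqref{E:comm1}, we obtain
$\Lambda^*(w)\le C'(\Lambda(w)+1)$, where $C'$ does not depend on $w$. It remains to take $w=\gamma^k$.
\end{proof}

\begin{theorem}\label{T:drift}
If an admissible pseudometric $D$ has zero drift, then $D(e,\gamma^k)=o(k)$ for every $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}
Let $\gamma=\gamma_s\gamma_u$ be the Jordan decomposition in ${\bf G}(\Q)$. Some power of the unipotent element
$\gamma_u$ belongs to $\Gamma$. Passing to a power of $\gamma$, we may assume that $\gamma_s,\gamma_u\in\Gamma$.
Since $d(e,\gamma_u^k)=O(\log k)$, it is enough to consider a semisimple $\gamma$. It lies in a maximal torus
${\bf T}$ defined over $\Q$, and after passing to a power once more we have $\gamma\in T$. Write $\gamma=ah$,
where $a\in T$ is hyperbolic and $h$ belongs to the maximal compact subgroup of $T$. By Lemma \ref{L:drift}(iii),
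$\chi(\gamma,\mu)\le\chi(a,\mu)$ for every $T$-invariant probability measure $\mu$. In particular
$\chi(\gamma,m)=0$.

If ${\bf T}$ is anisotropic over $\Q$, then $\chi(\gamma,\nu_T)=0$ by Lemma \ref{L:torus}, and we apply Lemma
\ref{L:nil} with $N=T$.

Otherwise $G_c$ is trivial and ${\bf T}$ has a non-trivial cocharacter defined over $\Q$. Let $b$ be its value at
the point $2$. The subgroup $N$ from (E1) is the group of real points of a unipotent $\Q$-group, so its orbit is
compact. Since $\gamma$ commutes with $b$, it normalizes $N$. By Lemma \ref{L:drift}(i), the number
$\chi(\gamma,\nu_Nb^j)$ does not depend on $j$. So (E1) and Lemma \ref{L:drift}(ii) give
$\chi(\gamma,\nu_N)\le\chi(\gamma,m)=0$, and Lemma \ref{L:nil} applies again.
\end{proof}

\begin{corollary}\label{C:slow}
If $\pi$ is essentially unitary and $D_\pi$ has zero drift, then $\pi$ is slow.
\end{corollary}

\begin{proof}
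By \eqref{E:norms} and \eqref{E:Dpi}, $\|\pi(\gamma)^kv\|_e\le e^{D_\pi(e,\gamma^k)}\|v\|_e$ for all $v$. So the
spectral radius of $\pi(\gamma)$ is at most $1$, and we use Lemma \ref{L:BW}.
\end{proof}

\section{Positive drift and invariant subspaces}\label{S:positive}

We return to the original group $G$. In this section $\pi$ is an essentially unitary representation in a
separable Hilbert space $\cH$, and $\chi$ is the drift of $D_\pi$. A measurable map $f$ from $G$ to the
Hilbert--Schmidt class $\Sch_2$ is called {\it equivariant} if
$$f(\gamma g)=\pi(\gamma)f(g)\pi(\gamma)^{-1}\qquad(\gamma\in\Gamma).$$
Maps which agree almost everywhere are identified. The group $G$ acts on equivariant maps by the formula
$(h\cdot f)(g)=f(gh)$. We denote by $\tau_f(g)$ the operator norm of $f(g)$ in the space $(\cH,\|\cdot\|_g)$. By
\eqref{E:norms}, $\tau_f$ is a function on $\Omega$.

\subsection{Lyapunov idempotents}

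We use the following case of the infinite-dimensional multiplicative ergodic theorem (\cite{Thi}, \cite{LL}; the
first results for Hilbert spaces are in \cite{Rue}).
\medskip

{\it Let $T$ be an invertible ergodic transformation of a Lebesgue probability space. Let $\alpha$ be a strongly
measurable map from this space to invertible operators on $\cH$ such that $\|\alpha(x)^{\pm1}\|$ is bounded and
all $\alpha(x)^*\alpha(x)-1$ are compact. Denote by $\alpha_n(x)$, $n\in\Z$, the cocycle generated by $\alpha$.
Then for every $\theta>0$ there is a strongly measurable family of idempotents $p(x)$ of constant finite rank such
that, for almost all $x$, we have $p(Tx)\alpha(x)=\alpha(x)p(x)$,
$$\lim_{n\to\infty}\frac1n\log\|\alpha_n(x)|_{\ker p(x)}\|\le\theta,$$
and every non-zero $v\in\ran p(x)$ satisfies
$$\lim_{n\to\infty}\frac1n\log\|\alpha_n(x)v\|>\theta,\qquad
\lim_{n\to\infty}\frac1n\log\|\alpha_{-n}(x)v\|<-\theta.$$}

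In the general theorem $\theta$ has to exceed the exponential growth rate of the essential norms of
$\alpha_n(x)$. Here these norms are at most $1$.

\begin{lemma}\label{L:lyap}
For each $a\in A\setminus\{e\}$ and $\theta>0$ there is an equivariant map $P_{a,\theta}$ whose values are
idempotents of constant finite rank and, for almost all $g$,
\begin{align}
\ker P_{a,\theta}(g)&=\{v:\ \limsup_{n\to\infty}\tfrac1n\log\|v\|_{ga^n}\le\theta\},\label{E:ker}\\
\ran P_{a,\theta}(g)&=\{v:\ \limsup_{n\to\infty}\tfrac1n\log\|v\|_{ga^{-n}}<-\theta\}.\label{E:ran}
\end{align}
These maps have the following properties.

{\rm (i)} $z\cdot P_{a,\theta}=P_{a,\theta}$ for every $z\in G$ commuting with $a$.

{\rm (ii)} Any two of them commute almost everywhere.

{\rm (iii)} If $P_{a,\theta}=P_{a^{-1},\theta}=0$, then $\chi(a,m)\le\theta$.
\end{lemma}

\begin{proof}
Identify $\Omega$ with a Borel fundamental domain in $G$. For $x\in\Omega$ write $xa=\gamma\, Tx$, where
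$\gamma\in\Gamma$ and $Tx\in\Omega$, and put
$$\alpha(x)=Q(Tx)^{1/2}\pi(\gamma)^{-1}Q(x)^{-1/2}.$$
Then $\|\alpha_n(x)Q(x)^{1/2}v\|=\|v\|_{xa^n}$ for all $n\in\Z$. By (F2) and \eqref{E:norms}, the theorem stated
above is applicable. We set $P_{a,\theta}(x)=Q(x)^{-1/2}p(x)Q(x)^{1/2}$ and extend this map to $G$ by
equivariance. It is $a$-invariant. The equality \eqref{E:ker} and the inclusion ``$\subset$'' in \eqref{E:ran}
are immediate.

To get the opposite inclusion it suffices to show that the subspace on the right in \eqref{E:ran} meets
$\ker P_{a,\theta}(x)$ only in $0$. For $v\in\ker P_{a,\theta}(x)$ we have
$$\|v\|_x\le q_n(T^{-n}x)\,\|v\|_{xa^{-n}},\qquad\text{where } q_n(y)=\|\alpha_n(y)|_{\ker p(y)}\|.$$
The functions $\frac1n\log q_n\circ T^{-n}$ converge in measure, and so almost everywhere along a subsequence, to
a constant not exceeding $\theta$. Hence $v=0$ if $v$ belongs to the right-hand side of \eqref{E:ran}.

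(i) The distance $d(gza^n,ga^n)$ does not depend on $n$. So the right-hand sides of \eqref{E:ker} and
\eqref{E:ran} are the same for $g$ and $gz$.

(ii) Let $f=P_{b,\theta'}\ne0$. By (i), $f(ga)=f(g)$, so the function $\log\tau_f(ga)-\log\tau_f(g)$ is bounded.
By Birkhoff's theorem, $\frac1n\log\tau_f(ga^{\pm n})$ converges almost everywhere, and the limit is $0$ by
recurrence. Since $\|f(g)v\|_{ga^n}\le\tau_f(ga^n)\|v\|_{ga^n}$ for $n\in\Z$, the operator $f(g)$ preserves both
subspaces \eqref{E:ker} and \eqref{E:ran}.

(iii) The number $D_\pi(g,ga^n)$ is the maximum of the logarithms of $\sup_v\|v\|_{ga^n}/\|v\|_g$ and
$\sup_v\|v\|_g/\|v\|_{ga^n}$. The second of these functions on $\Omega$ has the same distribution as
$\sup_v\|v\|_{ga^{-n}}/\|v\|_g$. Under our assumption both have exponential growth rate at most $\theta$.
\end{proof}

\subsection{Separately finite functions}

Let us say that a measurable function $f$ on $G$ is {\it $Z$-finite}, where $Z$ is a subgroup of $G$, if its
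right translates $z\cdot f$, $z\in Z$, span a finite-dimensional space. Translations are continuous with respect
to local convergence in measure. So the representation of a closed subgroup $Z$ in this space is continuous, and
its matrix coefficients are real analytic.

\begin{lemma}\label{L:finite}
Let $f$ be a measurable function on $G$ with values in a separable Hilbert space. Suppose that $G$ is generated
by finitely many closed connected subgroups $Z$ such that $f$ is $Z$-finite. Then $f$ is $G$-finite, and almost
all values of $f$ lie in one finite-dimensional subspace.
\end{lemma}

\begin{proof}
We show first that $f$ is essentially bounded on compact sets. The group $G$ is covered by the images of
countably many product maps $Z_1\times\dots\times Z_r\to G$, where the $Z_i$ are taken, with repetitions, from
the given family. By Sard's theorem, one of these maps is a submersion at some point. By analyticity it is a
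submersion almost everywhere. Let $z_i\in Z_i$ be independent random elements with absolutely continuous
compactly supported distributions. Then the distribution of $z=z_1\cdots z_r$ in $G$ is also absolutely
continuous and compactly supported.

Fix $i$, and let $f_1,\dots,f_n$ be a basis of the span $W_i$ of $Z_i\cdot f$. There are analytic functions $c_k$
on $Z_i$ such that, for almost every $g$, the equality $f(gh)=\sum_kc_k(h)f_k(g)$ holds for $h=e$ and for almost
all $h\in Z_i$. A non-zero function $c$ in the span of $c_1,\dots,c_n$ vanishes only on a null set. By
compactness of the unit sphere of this span, there is $\varepsilon>0$ such that, for each $c$ in it,
$|c(z_i)|\ge\varepsilon|c(e)|$ with probability at least $1-\frac1{2r}$. We choose one $\varepsilon$ for all $i$.
Taking $c=\sum_k(f_k(g),f(g))c_k$, we see that for almost every $g$
$${\rm Prob}\{\|f(gz_i)\|\ge\varepsilon\|f(g)\|\}\ge1-\frac1{2r}.$$
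By Fubini's theorem we may apply this successively at the points $g$, $gz_1$, $gz_1z_2,\dots$ So, for almost
every $g$,
$${\rm Prob}\{\|f(gz)\|\ge\varepsilon^r\|f(g)\|\}\ge\frac12 .$$
On the other hand, by absolute continuity, for each compact set there is $R$ such that
${\rm Prob}\{\|f(gz)\|>R\}<\frac12$ for all $g$ in this set. Thus $\|f(g)\|\le\varepsilon^{-r}R$ almost
everywhere on it.
\medskip

Now we can regard $f$ as a vector-valued distribution. Let $\mathcal{U}$ be the algebra of left-invariant
differential operators on $G$. The space $V=\mathcal{U}f$ is the union of an increasing sequence of
finite-dimensional subspaces $V_n$. Since $Z_i$ is connected, $W_i$ is spanned by the derivatives of $f$ along
$Z_i$, whence $V=\mathcal{U}W_i$. It follows that $V$ is invariant under translations by $Z_i$. The groups
$Z_1,\dots,Z_r$ generate $G$, because their product has an interior point. So $V$ is $G$-invariant.

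The closed sets $\{h\in G: h\cdot f\in V_n\}$ cover $G$. By Baire's theorem one of them has an interior point
$h_0$. Then $h\cdot f\in h_0^{-1}\cdot V_n$ for all $h$ near $e$. Differentiating in $h$, we get
$V\subset h_0^{-1}\cdot V_n$. Therefore $f$ is $G$-finite.

Finally, write $f(gh)=\sum_kc_k(h)f_k(g)$, where now $\{f_k\}$ is a basis of the span of $G\cdot f$. For a
suitable $g$ this holds for almost all $h\in G$, which gives the last statement.
\end{proof}

\subsection{Removing the positive exponents}

Fix a regular element $a_*\in A$. The weights of $\fa$ in finite-dimensional representations of $G$ lie in a
discrete subgroup of $\fa^*$. The set of weights of each representation is invariant under the Weyl group, and
the Weyl orbit of $\log a_*$ spans $\fa$. Hence there is a constant $\kappa>0$ such that in every non-trivial
continuous finite-dimensional representation of $G$ the element $a_*$ has an eigenvalue $e^\omega$ with
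$\omega\in\R$ and $|\omega|\ge4\kappa$. This constant does not depend on $\pi$.

\begin{lemma}\label{L:key}
Suppose that $P_{a_0,\theta_0}\ne0$ for some $a_0\in A\setminus\{e\}$ and $\theta_0>0$. Then

{\rm (i)} there is a closed $\pi$-invariant subspace $Y$ of finite codimension such that
$\ran P_{a_0,\theta_0}(g)\not\subset Y$ for almost all $g$;

{\rm (ii)} $\chi(a_*,m)\ge2\kappa$.
\end{lemma}

\begin{proof}
Consider finite products of the maps $P_{a,\theta}$ which contain the factor $P_{a_0,\theta_0}$. By Lemma
\ref{L:lyap}, they are $A$-invariant equivariant maps with idempotent values. By (F2), each of them has constant
rank. Let $\sigma$ be a non-zero product of the smallest rank, and put $E(g)=\ran\sigma(g)$. For all $a$ and
$\theta$, either $P_{a,\theta}\sigma=0$ or $P_{a,\theta}\sigma=\sigma$.

For $a\in A$, let $e^{j(g,a)}$ be the ratio of the volume elements defined on $E(g)$ by the norms
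$\|\cdot\|_{ga}$ and $\|\cdot\|_g$. Then $j(\cdot,a)$ is a function on $\Omega$ bounded by a constant multiple
of $d(e,a)$, and $j(g,ab)=j(g,a)+j(ga,b)$ almost everywhere. So
$$\lambda(X)=\int_\Omega j(x,\exp X)\,dm(x)$$
is a linear form on $\fa$. By Birkhoff's theorem, $\frac1nj(g,a^n)\to\lambda(\log a)$ almost everywhere for each
$a\ne e$. By \eqref{E:ran}, the norms of all vectors of $E(g)$ decay exponentially along $ga_0^{-n}$. So
Hadamard's inequality gives $\lambda\ne0$. The same inequality shows that if $\lambda(\log a)>0$, then for a
sufficiently small $\theta>0$ the space $E(g)$ is not contained in the subspace \eqref{E:ker}. For such $a$ and
$\theta$ we have, by the choice of $\sigma$,
\begin{equation}\label{E:dom}
\sigma=P_{a,\theta}\,\sigma P_{a,\theta}.
\end{equation}

Let $W$ be the space of all $a$-invariant equivariant maps $f$ with $f=P_{a,\theta}fP_{a,\theta}$. If
$f_1,\dots,f_n\in W$, then the space of linear relations between the operators $f_1(g),\dots,f_n(g)$ is an
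$a$-invariant measurable function on $\Omega$, so it is constant by (F2). It follows that
$\dim W\le(\rank P_{a,\theta})^2$. By Lemma \ref{L:lyap}(i), $W$ is invariant under the centralizer $Z_G(a)$.
Thus \eqref{E:dom} shows that $\sigma$ is $Z_G(a)$-finite whenever $\lambda(\log a)>0$.

For each root $\beta\notin\R\lambda$ choose $a_\beta\in\exp(\ker\beta)$ with $\lambda(\log a_\beta)>0$. The Lie
algebra of $Z_G(a_\beta)$ contains $\fg_\beta$. By Lemma \ref{L:roots}, the groups $Z_G(a_\beta)^0$ generate $G$.
So Lemma \ref{L:finite} applies to $\sigma$.
\medskip

(i) Let $\M$ be the smallest finite-dimensional subspace of $\Sch_2$ containing almost all values of $\sigma$. It
is spanned by operators of finite rank, and it is invariant under conjugation by $\pi(\Gamma)$. So
$Y=\bigcap_{S\in\M}\ker S$ is a closed invariant subspace of finite codimension. For almost all $g$ we have
$Y\subset\ker\sigma(g)$. Hence the non-zero subspace $E(g)$ of $\ran P_{a_0,\theta_0}(g)$ is not contained in
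$Y$.
\medskip

(ii) Assume that $\sigma$ is constant. Then $E=E(g)$ is a $\pi$-invariant subspace, and
$|\det(\pi(\gamma)|_E)|=1$ by (F3). So the volume of the set $\{v\in E:\|v\|_g\le1\}$ is a function on $\Omega$.
It tends to infinity along almost every trajectory $ga_0^{-n}$, which contradicts recurrence.

Thus the finite-dimensional representation of $G$ in the span of $G\cdot\sigma$ is non-trivial. So there is a
non-zero equivariant map $f$ with $f(ga_*)=e^\omega f(g)$ and $|\omega|\ge4\kappa$. At the points where
$f(g)\ne0$ we have
$$|\log\tau_f(ga_*^n)-\log\tau_f(g)-n\omega|\le2D_\pi(g,ga_*^n).$$
By Kingman's subadditive ergodic theorem, $\frac1nD_\pi(g,ga_*^n)\to\chi(a_*,m)$ almost everywhere. By
recurrence, $\log\tau_f(ga_*^n)$ is bounded along a subsequence. Therefore $|\omega|\le2\chi(a_*,m)$.
\end{proof}

\begin{proposition}\label{P:cofinite}
There is a closed invariant subspace $Y\subset\cH$ of finite codimension such that $\pi|_Y$ is slow.
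\end{proposition}

\begin{proof}
We may assume that $\dim\cH=\infty$. The constructions of this section apply to the restriction of $\pi$ to a
closed invariant subspace $Y$, with the restricted norms $\|\cdot\|_g$. Denote the resulting objects by
$P^Y_{a,\theta}$ and $\chi^Y$. By \eqref{E:ran},
$$\ran P^Y_{a,\theta}(g)=Y\cap\ran P_{a,\theta}(g).$$
Among the closed invariant subspaces of finite codimension choose $Y$ for which the number
$\rank P^Y_{a_*,\kappa}+\rank P^Y_{a_*^{-1},\kappa}$ is minimal. This number is $0$, because otherwise Lemma
\ref{L:key}(i), applied to $\pi|_Y$, would allow us to decrease it. So $\chi^Y(a_*,m)\le\kappa$ by Lemma
\ref{L:lyap}(iii). Now Lemma \ref{L:key}(ii) shows that $P^Y_{a,\theta}=0$ for all $a$ and all $\theta>0$. Using
Lemma \ref{L:lyap}(iii) again, we see that $\pi|_Y$ has zero drift. By Corollary \ref{C:slow}, it is slow.
\end{proof}

\section{Superrigidity for essentially unitary representations}\label{S:main}

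From now on Hilbert spaces need not be separable.

\begin{theorem}\label{T:split}
Let $\pi$ be an essentially unitary representation of $\Gamma$ in $\cH$. Then $\cH$ is the direct sum of closed
invariant subspaces $F$ and $Y$ such that $\pi|_Y$ is slow, $\dim F<\infty$, and $\pi|_F$ has no non-zero slow
subrepresentations or quotients.
\end{theorem}

\begin{proof}
The smallest subspace which reduces all $\pi(\gamma)$ and contains the ranges of all
$\pi(\gamma)^*\pi(\gamma)-1$ is separable, and $\pi$ is unitary on its orthogonal complement. So we may assume
that $\cH$ is separable.

By complete reducibility, every finite-dimensional representation $V$ has the form $V_0\oplus V_1$, where $V_0$
is slow and no irreducible summand of $V_1$ is slow. Then $V_1$ has no non-zero slow subrepresentations or
quotients.

Let $Y'$ be the subspace given by Proposition \ref{P:cofinite}. Decompose $\cH/Y'=V_0\oplus V_1$ as above, and
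let $Y$ be the preimage of $V_0$. Then $\pi|_Y$ is slow and $\cH/Y\cong V_1$.

Next we apply Proposition \ref{P:cofinite} to $\pi^\vee$ and pass to the orthogonal complement. We get a
finite-dimensional $\pi$-invariant subspace $F'$ such that the representation in $\cH/F'$ is slow. Decompose
$F'=F_0\oplus F$ as above, with slow $F_0$. Then the representation in $\cH/F$ is also slow.

Now $F\cap Y$ is a slow subrepresentation of $F$, and $\cH/(F+Y)$ is a slow quotient of $V_1$. Hence both are
zero.
\end{proof}

To unitarize the slow part we use strong property (T). It was introduced by Lafforgue \cite{Laf}. For all
lattices of higher rank it was proved by de la Salle \cite{Sal}, following the work \cite{Laf}, \cite{LS} on the
ambient groups. We need the following consequence of \cite{Sal}.

\begin{itemize}
\item[(T)] Let $\mathcal{E}$ be a Hilbert space or, more generally, a complex interpolation space
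$[\mathcal{E}_0,\mathcal{E}_1]_\theta$, $0<\theta<1$, where $\mathcal{E}_1$ is a Hilbert space. For every slow
linear representation $\varrho$ of $\Gamma$ in $\mathcal{E}$ there are finitely supported probability measures
$\mu_n$ on $\Gamma$ such that $\sum_\gamma\mu_n(\gamma)\varrho(\gamma)$ converges in norm to a projection onto
the space of invariant vectors.
\end{itemize}

The spaces $\C\oplus\Sch_p$, $2\le p<\infty$, are of this form. For $p=2$, which is enough for all our statements
on Pontryagin spaces, only the Hilbert space case of (T) is needed.

\begin{lemma}\label{L:unit}
Let $2\le p<\infty$ and let $\pi$ be a slow $\Sch_p$-unitary representation. Then there is a positive invertible
operator $R\in1+\Sch_p$ such that the scalar product $(Rx,y)$ is $\pi$-invariant.
\end{lemma}

\begin{proof}
Put $\Pi=\pi\oplus\pi^\vee$ and $b(\gamma)=\Pi(\gamma)\Pi(\gamma)^*-1\in\Sch_p$; in the real case we pass to the
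complexification. The identity $b(\gamma\delta)=b(\gamma)+\Pi(\gamma)b(\delta)\Pi(\gamma)^*$ shows that
$\|b(\gamma)\|_p$ grows subexponentially in $|\gamma|$. It also shows that
$$\varrho(\gamma)(t,S)=\bigl(t,\ \Pi(\gamma)S\Pi(\gamma)^*+t\,b(\gamma)\bigr)$$
is a slow linear representation in $\C\oplus\Sch_p$. We apply (T) and evaluate at the vector $(1,0)$. It follows
that the operators
$$S_n=\sum_\gamma\mu_n(\gamma)\pi(\gamma)\pi(\gamma)^*,\qquad
S_n'=\sum_\gamma\mu_n(\gamma)(\pi(\gamma)\pi(\gamma)^*)^{-1}$$
converge in norm, and that $S=\lim S_n$ belongs to $1+\Sch_p$ and satisfies $\pi(\gamma)S\pi(\gamma)^*=S$. By
operator convexity of the inverse, $S_n^{-1}\le S_n'$. So $S$ is invertible, and we take $R=S^{-1}$. In the real
case all $S_n$ are real operators, and hence so is $R$.
\end{proof}

\begin{theorem}\label{T:main}
Let $G$ be a connected semisimple Lie group with finite center whose simple factors have real rank at least two,
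and let $\Gamma$ be an irreducible lattice in $G$. Let $2\le p<\infty$ and let $\pi$ be an $\Sch_p$-unitary
representation of $\Gamma$ in a real or complex Hilbert space. Then there is a positive invertible operator
$R\in1+\Sch_p$ such that $R^{1/2}\pi R^{-1/2}$ is the orthogonal direct sum of a finite-dimensional
representation and a unitary representation.
\end{theorem}

\begin{proof}
Take $F$ and $Y$ from Theorem \ref{T:split}. We define a new scalar product on $\cH$ as follows. On $F$ it is the
original one, on $Y$ it is the invariant product from Lemma \ref{L:unit}, and $F$ is orthogonal to $Y$. Since $Y$
has finite codimension, this product has the form $(Rx,y)$ with a positive invertible $R\in1+\Sch_p$.
\end{proof}

For $p=2$ the theorem has a geometric meaning. Positive invertible operators in $1+\Sch_2$ form a Riemannian
symmetric space of non-positive curvature and infinite rank, and $\Gamma$ acts on it by the isometries
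$S\mapsto\pi(\gamma)S\pi(\gamma)^*$. The theorem gives an invariant totally geodesic submanifold of finite
dimension, namely a copy of the cone of positive invertible operators on $F$.

\section{Applications: operator balls and Pontryagin spaces}\label{S:appl}

Let $K$ and $H$ be non-zero real or complex Hilbert spaces. We supply $\cH=H\oplus K$ with the indefinite form
$[x,y]=(Jx,y)$, where $J=P_H-P_K$. The following facts are standard, see \cite{AI} and \cite{OST2}. An invertible
operator $U=(U_{ij})_{i,j=1}^2$ preserving this form is called {\it $J$-unitary}. It defines the {\it
fractional-linear transformation}
$$w_U(X)=(U_{11}X+U_{12})(U_{21}X+U_{22})^{-1}$$
of $\B$. The map $U\mapsto w_U$ is a homomorphism whose kernel consists of the scalars of modulus one. For
complex spaces of different dimensions its image is the whole group of biholomorphic automorphisms of $\B$
\cite{Fra}. For $B\in\B$ the operator
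$$U_B=\begin{pmatrix}(1-BB^*)^{-1/2}&B(1-B^*B)^{-1/2}\\ B^*(1-BB^*)^{-1/2}&(1-B^*B)^{-1/2}\end{pmatrix}$$
is $J$-unitary, and $M_B=w_{U_B}$ is the {\it M\"obius transformation} sending $0$ to $B$. If $w_U(0)=B$, then
$U_B^{-1}U$ is block diagonal and unitary. Finally, suppose that $\cH$ is the $J$-orthogonal direct sum of a
closed uniformly positive subspace $\cH_+$ and a closed uniformly negative subspace $\cH_-$. Then there is
$B\in\B$ with $\cH_+=U_BH$ and $\cH_-=U_BK=\{Bx\oplus x:x\in K\}$.

\begin{theorem}\label{T:ball}
Let $\Gamma$ act on $\B$ by fractional-linear transformations $w_\gamma$. Suppose that $w_\gamma(0)\in\Sch_p$ for
all $\gamma$, where $2\le p<\infty$; this holds automatically if $\dim K<\infty$. Then there are
$B\in\B\cap\Sch_p$ and orthogonal decompositions $K=K_0\oplus K_1$, $H=H_0\oplus H_1$ with finite-dimensional
$K_0$ and $H_0$ such that
$$M_B^{-1}w_\gamma M_B(X_0\oplus X_1)=w^0_\gamma(X_0)\oplus V_\gamma X_1W_\gamma^{-1}$$
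for all $X_i\in L(K_i,H_i)$ with $\|X_i\|<1$. Here $w^0_\gamma$ are fractional-linear transformations of the unit
ball $\B_0$ of $L(K_0,H_0)$, and $V_\gamma$, $W_\gamma$ are unitary operators. In particular, the
finite-dimensional ball $M_B(\B_0\oplus0)$ is $\Gamma$-invariant.
\end{theorem}

\begin{proof}
Choose $J$-unitary operators $\pi(\gamma)$ with $w_\gamma=w_{\pi(\gamma)}$ and $\pi(e)=1$. They form a
representation in our sense. It is $\Sch_p$-unitary, because $U_X-1\in\Sch_p$ for $X\in\B\cap\Sch_p$. Let $F$,
$Y$ and $R$ be as in the proof of Theorem \ref{T:main}.

Let $P_Y$ be the orthogonal projection onto $Y$. The operator $P_YJ|_F$ intertwines $\pi|_F$ with the slow
representation $(\pi|_Y)^\vee$, so it is zero. Thus $F$ and $Y$ are orthogonal both for the form $[x,y]$ and for
the scalar product $\langle x,y\rangle=(Rx,y)$.

We have $[x,y]=\langle Sx,y\rangle$, where the operator $S=R^{-1}J$ is invertible and selfadjoint with respect to
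$\langle\cdot,\cdot\rangle$. It preserves $F$ and $Y$. On $Y$ it commutes with $\pi$, because there both forms
are invariant. Let $\cH_+$ and $\cH_-$ be its spectral subspaces for the positive and the negative half-line.
They are $J$-orthogonal and uniformly definite, and
$$\cH_\pm=(F\cap\cH_\pm)+(Y\cap\cH_\pm),$$
where the subspaces $Y\cap\cH_\pm$ are $\pi$-invariant.

Take $B\in\B$ with $\cH_+=U_BH$ and $\cH_-=U_BK$. Since $S-J\in\Sch_p$, the Riesz projection $E$ of $S$ onto
$\cH_-$ satisfies $E-P_K\in\Sch_p$. So $P_HE\in\Sch_p$, and the equality $Bx=P_HE(Bx\oplus x)$ shows that
$B\in\Sch_p$. Let $H_0,K_0,H_1,K_1$ be the images under $U_B^{-1}$ of $F\cap\cH_+$, $F\cap\cH_-$, $Y\cap\cH_+$,
$Y\cap\cH_-$, respectively. The $J$-unitary operators $U_B^{-1}\pi(\gamma)U_B$ preserve each of the subspaces
$H_0\oplus K_0$, $H_1$ and $K_1$, and they are unitary on the last two. This gives the required formula.
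\end{proof}

For balls of small rank we get a fixed point theorem in which, in contrast with \cite{OST1} and \cite{OST2},
nothing is assumed about the orbits.

\begin{corollary}\label{C:fixed}
If $\dim K$ is smaller than the real rank of each simple factor of $G$, then every action of $\Gamma$ on $\B$ by
fractional-linear transformations has a fixed point in $\B$. In particular, this holds for $\Gamma=SL_n(\Z)$ and
$\dim K\le n-2$.
\end{corollary}

\begin{proof}
It suffices to find a fixed point in $\B_0$. The fractional-linear transformations of $\B_0$ form a linear
reductive Lie group of real rank at most $\dim K$. If the image of $\Gamma$ in this group were unbounded, then by
Margulis superrigidity \cite{Mar} its Lie algebra would contain a simple factor of $\fg$. This is impossible by
the assumption on the ranks. So the image is relatively compact, and it has a fixed point by Cartan's theorem.
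\end{proof}

If $\dim K=k<\infty$, then $(\cH,[\cdot,\cdot])$ is the {\it Pontryagin space} $\Pi_k$.

\begin{corollary}\label{C:pontr}
Let $\pi$ be a representation of $\Gamma$ by $J$-unitary operators in a real or complex Pontryagin space. Then
the space is the $J$-orthogonal direct sum of a finite-dimensional invariant subspace and a closed invariant
subspace which is a Hilbert space with respect to $[\cdot,\cdot]$. In particular, $\Gamma$ has no irreducible
$J$-unitary representations in infinite-dimensional spaces $\Pi_k$ with $k\ge1$.
\end{corollary}

\begin{proof}
In the notation of the proof of Theorem \ref{T:ball}, take the subspaces $F+(Y\cap\cH_-)$ and $Y\cap\cH_+$.
\end{proof}

A function $\varphi$ on a group is called {\it quasi-positive definite} if
$\varphi(\gamma^{-1})=\overline{\varphi(\gamma)}$ and the number of negative eigenvalues of the matrices
$(\varphi(\gamma_i^{-1}\gamma_j))$ is bounded. Bounded functions of this kind were described in \cite{KST}. On
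lattices of higher rank the boundedness assumption can be dropped.

\begin{corollary}
Every quasi-positive definite function on $\Gamma$ is the sum of a positive definite function and a matrix
coefficient of a finite-dimensional representation.
\end{corollary}

\begin{proof}
Such a function has the form $[\pi(\gamma)x,x]$ for a linear $J$-unitary representation $\pi$ in a Pontryagin or
Hilbert space, see \cite[Section 5]{KST}. It remains to decompose $x$ according to Corollary \ref{C:pontr}.
\end{proof}

\begin{remark}
{\rm Some assumptions both on $G$ and on $\pi$ are necessary. The groups $SO(1,n)$ and their lattices act on the
infinite-dimensional real Hilbert ball (the case $\dim K=1$) with limit sets of infinite-dimensional span
\cite{MP}, so they preserve no finite-dimensional sub-ball. Next, our lattices contain non-abelian free
subgroups, and hence have bounded representations which are not unitarizable \cite{Pis}. Such a representation
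cannot be the sum of a finite-dimensional and a unitarizable one. Its direct sum with the contragredient
representation is $J$-unitary for a form with infinitely many negative squares \cite[Section 4]{KST}. Thus the
Schatten class condition cannot be omitted in Theorems \ref{T:main} and \ref{T:ball}.}
\end{remark}

\end{document}
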